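\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\qq}{\mathbb Q}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\MM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sExt}{\mathcal Ext}
\newcommand{\Mint}{M^{\mathrm{int}}}
\newcommand{\nch}{\widetilde{\mathrm{ch}}}
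\newcommand{\pD}{{}^{\mathfrak p}\!D}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}

\title[One-dimensional sheaves and stabilization]{One-dimensional sheaves on surfaces and cohomological stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study moduli spaces of semistable one-dimensional sheaves on a smooth complex projective surface $S$ as the ample curve class $nH$ grows. Over the locus of integral curves we prove, for every $S$ and in a range of degrees linear in $n$, that the intersection cohomology is freely generated by tautological classes, that the perverse Betti numbers are given by a product formula, and that the perverse filtration equals the Chern filtration. We define a number $\lambda(S,H)$ and prove that if $\lambda(S,H)<1$, then the whole moduli space is irreducible and satisfies the same statements. We also show that stabilization to the Betti numbers of the Hilbert scheme of points is false in general: it fails for every smooth surface of degree at least five in $\pp^3$. For surfaces of Picard number one our condition is necessary and sufficient.
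\end{abstract}

\maketitle

\section{Introduction}

The Betti numbers of the Hilbert scheme of $m$ points on a surface $S$ stabilize as $m\to\infty$. The goal of this paper is to decide whether the same stable numbers govern moduli spaces of one-dimensional sheaves on an arbitrary surface. We show that they always do over the locus of integral curves, together with the refinements known for del Pezzo surfaces. For the whole moduli space the answer depends on the curves $C\subset S$ with $K_S\cdot C>0$. We give a numerical condition under which it is positive, and examples in which it is negative.

\subsection{The stabilization problem}\label{subsec_problem}

Fix a smooth projective surface $S$ with Betti numbers $b_i$, and an ample divisor $H$. Let $L$ be a line bundle numerically equivalent to $nH$, with $n\gg0$. Let $M=M_{L,\chi}$ be the moduli space of pure one-dimensional sheaves with determinant $L$ and Euler characteristic $\chi$, semistable for a chosen polarization. The Fitting support defines a projective morphism
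$$h:M\to |L|=\pp^N .$$
It induces a perverse filtration $P_\bullet$ on $\IH^*(M)$, see \S\ref{subsec_perverse}. Put
\begin{equation}\label{eqn_product}
\Phi_S(x,t)=(1-xt)\prod_{k\ge0}
\frac{(1+x^{k+1}t^{k})^{b_1}(1+x^{k+1}t^{k+2})^{b_1}}
{(1-x^{k+2}t^{k})(1-x^{k+1}t^{k+1})^{b_2}(1-x^{k}t^{k+2})}.
\end{equation}
By G\"ottsche's formula \cite{Got}, $\Phi_S(t,t)=\sum_j b_j^\infty(S)t^j$ is the series of stable Betti numbers of the Hilbert schemes $S^{[m]}$. Coskun and Woolf \cite{CW} conjectured that these are the stable Betti numbers of moduli spaces of sheaves of any positive rank. In rank zero the problem is the following.

\begin{question}\label{question}
Fix $j$. Is $\dim\IH^j(M_{L,\chi})=b_j^\infty(S)$ for all $\chi$ once $n\gg0$? If so, are the perverse Betti numbers eventually the coefficients of \eqref{eqn_product}, and is the perverse filtration eventually the Chern filtration defined by tautological classes?
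\end{question}

For del Pezzo surfaces the perverse Betti numbers are the refined BPS invariants of the total space of $K_S$. The product formula and the identity ``$P=C$'' were conjectured for $\pp^2$ by Kononov, Pi and Shen \cite{KPS}. Pi, Shen, Si and Zhang \cite{PSSZ} proved their asymptotic forms for del Pezzo surfaces, using the Fourier transform of Maulik, Shen and Yin \cite{MSY}; see also \cite{SZ1}. Si and Zhang \cite{SZ2} took up other surfaces. They obtain the stable Betti numbers under hypotheses that include the irreducibility of $M$, with applications to surfaces of Kodaira dimension zero and a refinement for Enriques surfaces.

\subsection{Sheaves with integral support}

Let $\Mint\subset M$ be the open set of sheaves with integral Fitting support. It carries a twisted universal sheaf, whose normalized Chern character $\nch$ is defined in \S\ref{subsec_taut}. For $\gamma\in H^a(S)$ we set
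$$\psi_k(\gamma)=k!\int_S\gamma\cdot\nch_{k+1}\ \in H^{2k+a-2}(\Mint),$$
and we give this class \emph{weight} $k$. Let $\sA$ be the free graded-commutative algebra on the symbols $\psi_k(\gamma)$, linear in $\gamma$, where
\begin{equation}\label{eqn_generators}
\gamma\in
\begin{cases}
H^4(S) & \text{if } k=0,\\
H^1(S)\oplus H^2(S)_{\mathrm{prim}}\oplus H^3(S)\oplus H^4(S) & \text{if } k=1,\\
H^*(S) & \text{if } k\ge2.
\end{cases}
\end{equation}
Here $H^2(S)_{\mathrm{prim}}$ is the orthogonal complement of $H$. The part of $\sA$ of weight $i$ and degree $i+j$ has dimension equal to the coefficient of $x^it^j$ in $\Phi_S$. The \emph{Chern filtration} $C_i$ is the span of the monomials of weight at most $i$.

\begin{thm}[\S\ref{subsec_proofs}]\label{thm_integral}
For every $S$ and $H$ there is a constant $c>0$ such that the following hold for $n\gg0$, all $L\equiv nH$ and all $\chi$.
\begin{enumerate}
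\item The map $\sA\to\IH^*(\Mint)$ is bijective in degrees at most $cn$.
\item For $i+j\le cn$, the dimension of $\gr^P_i\IH^{i+j}(\Mint)$ is the coefficient of $x^it^j$ in $\Phi_S$.
\item For $j\le cn$ we have $P_\bullet\IH^j(\Mint)=C_\bullet\IH^j(\Mint)$.
\end{enumerate}
\end{thm}

Part (2) comes from a comparison with relative Hilbert schemes, as in \cite{PSSZ}, \cite{SZ2}. For (1) and (3) we use Hecke modifications at a point of $S$. The idea of controlling a perverse filtration by Hecke operators is due to Hausel, Mellit, Minets and Schiffmann \cite{HMMS}. Our argument needs only the commutators of these operators with tautological classes, and it does not use the Fourier transform.

\subsection{The whole moduli space}

Write $K=K_S$, and $a^+=\max(a,0)$ for a real number $a$.

\begin{defn}\label{defn_lambda}
We define
$$\lambda(S,H)=\sup_{\Delta}\ \frac{\sum_i x_i^2\,(K\cdot C_i)^+}{H^2-(H-\Delta)^2}.$$
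Here $\Delta=\sum x_iC_i$, with distinct integral curves $C_i$, runs over the nonzero effective $\qq$-divisors such that $H-\Delta$ is nef. The denominator is at least $H\cdot\Delta>0$.
\end{defn}

\begin{thm}[\S\ref{subsec_proofs}]\label{thm_whole}
Suppose that $\lambda(S,H)<1$. For $n\gg0$, all $L\equiv nH$, all $\chi$ and every polarization, $M_{L,\chi}$ is irreducible of dimension $L^2+\chi(\sO_S)$, and
$$\IH^j(M_{L,\chi})\to\IH^j(\Mint)$$
is an isomorphism of filtered vector spaces for $j\le cn$. Thus all parts of Question \ref{question} have a positive answer.
\end{thm}

If $-K$ is nef, then $\lambda(S,H)=0$ for every $H$. This covers del Pezzo, K3, abelian, Enriques and bielliptic surfaces, with no genericity or coprimality assumption. The theorem also applies to all ample classes on Hirzebruch surfaces. It applies to every relatively minimal ruled or elliptic surface after enough fibres are added to $H$; see Example \ref{example_lambda}.

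\subsection{Counterexamples}

Some hypothesis is needed in Theorem \ref{thm_whole}.

\begin{thm}[\S\ref{subsec_counter}]\label{thm_counter}
Let $C\subset S$ be an ample integral curve with $K\cdot C\ge C^2$. Let $\chi=-1$, or let $\chi$ be arbitrary if $C$ is smooth. For every $m\gg0$ there is $j\in\{0,\,2\chi(\sO_S)-2\}$ with
$$\dim\IH^j(M_{\sO(mC),\chi})>b_j^\infty(S).$$
In particular Question \ref{question} has a negative answer for the hyperplane class on every smooth surface of degree at least five in $\pp^3$.
\end{thm}

\begin{cor}[\S\ref{subsec_picard}]\label{cor_picard}
For a surface $S$ of Picard number one the following are equivalent:
\begin{enumerate}
\item the first part of Question \ref{question} has a positive answer;
\item $K\cdot C<C^2$ for every integral curve $C\subset S$;
\item $\lambda(S,H)<1$.
\end{enumerate}
\end{cor}

For larger Picard number we do not decide whether $\lambda(S,H)<1$ is necessary.

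\subsection{Outline}
In \S\ref{sec_prelim} we collect the facts we need on compactified Jacobians and define the tautological classes. In \S\ref{sec_dimension} we bound the dimension of the locus of sheaves with non-integral support. In \S\ref{sec_hecke} we use Hecke operators to prove $C_\bullet\subset P_\bullet$. The stable cohomology is computed in \S\ref{sec_stable}, and the counterexamples are given in \S\ref{sec_counter}.

\subsection{Convention}
We work over $\cc$, with rational cohomology. Moduli spaces carry their reduced structure. The intersection cohomology of a reducible variety is the direct sum over its irreducible components. Intersection complexes are normalized to be perverse. We write $g=1+(L^2+K\cdot L)/2$ and $q=h^1(\sO_S)$. For $n\gg0$ we have $N=\chi(L)-1$, so that $N+g=L^2+\chi(\sO_S)$. The constants implied by $O(\cdot)$ and by ``$n\gg0$'' depend only on $S$ and $H$.

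\section{Preliminaries on compactified Jacobians and tautological classes}\label{sec_prelim}

In this section we fix a smooth open subset of the moduli space and recall the known results about it.

\subsection{The perverse filtration}\label{subsec_perverse}

Let $X$ be an irreducible variety and $h:X\to B$ a projective morphism onto an open subset of $|L|$. We define $P_i\IH^*(X)$ to be the image of
$$H^*\bigl(B,\ptau_{\le N+i}(Rh_*\IC_X[-\dim X])\bigr)\to\IH^*(X).$$

\begin{lem}\label{lem_restriction}
Let $V\subset B$ be open, and suppose that $Y=X\setminus h^{-1}(V)$ has codimension at least $r$. Then $\IH^j(X)\to\IH^j(h^{-1}(V))$ is an isomorphism of filtered vector spaces for $j<r$.
\end{lem}

\begin{proof}
The $!$-restriction of $\IC_X$ to $Y$ lies in $\pD^{\ge1}$. Hence $H^j_Y(X,\IC_X[-\dim X])=0$ for $j\le r$, and the map is bijective for $j<r$. By the decomposition theorem \cite{BBD}, it is the direct sum of the restriction maps for the perverse cohomology sheaves of $Rh_*\IC_X$. So each of these is bijective as well.
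\end{proof}

\subsection{Curves of small cogenus}\label{subsec_U}

The space $\Mint$ is the relative compactified Jacobian of the family of integral curves in $|L|$. Its fibres are irreducible of dimension $g$ by \cite{AIK}. Hence $\Mint$ is irreducible of dimension $N+g$.

Choose $n_0\ge2$ such that every line bundle numerically equivalent to $mH$, with $m\ge n_0$, is very ample. From now on we put
$$r=\lfloor n/n_0\rfloor .$$
Then $L$ is a tensor product of $r$ very ample line bundles. Hence it is $r$-very ample: $H^0(L)\to H^0(L|_W)$ is onto for every subscheme $W$ of length at most $r+1$.

The cogenus $\delta(C)$ of an integral curve $C\subset S$ is the length of the subscheme defined by its conductor ideal. Let $U\subset|L|$ be the open set of integral curves with $\delta(C)\le r$. Let $\pi:\sC\to U$ be the universal curve, and put
$$J_\chi=h^{-1}(U)\subset M_{L,\chi},\qquad \sK_\chi=Rh_*\qq_{J_\chi}.$$
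Tensoring with $L$ gives $J_\chi\cong J_{\chi+L^2}$. We use the following three results.

\begin{enumerate}
\item[(a)] In a reduced family of integral curves on $S$ with constant cogenus, the tangent vectors at a general member $C$ are sections of the normal bundle lying in the conductor ideal of $C$; see \cite{DH}, \cite{DS}.
\item[(b)] Consider a family of integral locally planar curves over a smooth base. If at each member $C$ the tangent space of the base surjects onto $\sO_C$ modulo the conductor, then the relative compactified Jacobian is smooth; see \cite[\S B]{FGvS}.
\item[(c)] If the relative Hilbert scheme of $m$ points of a family of integral locally planar curves is smooth, then every simple summand of the direct image of its constant sheaf has full support; see \cite[Theorem 1]{MS} and \cite{MY}.
\end{enumerate}

Let $\sP_i$ be the intersection complex on $U$ of the local system $\bigwedge^iR^1\pi_*\qq$ on the locus of smooth curves.

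\begin{prop}\label{prop_U}
The integral curves outside $U$ have codimension greater than $r$ in $|L|$. The varieties $J_\chi$ are smooth, and
\begin{equation}\label{eqn_decomposition}
\sK_\chi\cong\bigoplus_{i=0}^{2g}\sP_i[-N-i].
\end{equation}
\end{prop}

\begin{proof}
By (a) and $r$-very ampleness, the curves of cogenus $\delta$ have codimension at least $\min(\delta,r+1)$. Smoothness follows from (b) and $r$-very ampleness. For $m\ge2g-1$ the Abel map
\begin{equation}\label{eqn_abel}
\sC^{[m]}\to J_{1-g-m},\qquad (W\subset C)\mapsto I_{W/C},
\end{equation}
is smooth, with projective spaces as fibres \cite{AK}. So $\sC^{[m]}$ is smooth, and $\sK_{1-g-m}$ is a summand of the complex in (c). This proves \eqref{eqn_decomposition} for $\chi\ll0$, and by periodicity for all $\chi$.
\end{proof}

\subsection{The twisted universal sheaf}\label{subsec_taut}

Put $\beta=c_1(L)$ and $\omega=\beta/L^2$, so that $\int_S\omega\beta=1$. Let $\eta$ be the hyperplane class of $|L|$, or any pullback of it.

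Let $\FF$ be a flat family, over a connected base $X$, of pure sheaves with Fitting support in $|L|$. Then $\ch_0(\FF)=0$ and $\ch_1(\FF)=\beta+\eta$. Hence there are unique $a\in\qq$ and $\epsilon\in H^2(X)$ such that
\begin{equation}\label{eqn_normalization}
\nch=\ch(\FF)\,e^{\epsilon+a\omega}\qquad\text{satisfies}\qquad \int_S\nch_2=0,\quad\int_S\omega\,\nch_2=0 .
\end{equation}
The class $\nch$ does not change if $\FF$ is tensored with a line bundle from $X$, or with $L$.

The stack of sheaves with integral support is a $\mathbb G_m$-gerbe over $\Mint$. For $m\gg0$ the line bundle $\det R\Gamma(F(mH))$ on it has weight $\nu>0$. Its bundle of trivializations is a $\mu_\nu$-gerbe $\sM\to\Mint$. So there is a universal sheaf $\FF$ on $\sM\times S$, which is a twisted sheaf in the sense of \cite{Lie}. A $\mu_\nu$-gerbe has the same rational cohomology and Borel--Moore homology as its base, and we identify them. We obtain $\nch\in H^*(\Mint\times S)$, and it pulls back to the normalized Chern character of any family.

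This defines the classes $\psi_k(\gamma)$ of the introduction. We call the subring that they generate \emph{tautological}. It is the image of $\sA$, because $\psi_0(\gamma)=\int_S\gamma(\beta+\eta)$ and $\psi_1(1)=\psi_1(\omega)=0$.

\begin{lem}\label{lem_fibre}
Let $C\in|L|$ be smooth and $J=h^{-1}(C)$. Let $\sL$ be a universal line bundle on $J\times C$, with $\epsilon$ and $a$ as in \eqref{eqn_normalization}. Then
$$\xi:=c_1(\sL)+\epsilon+a\omega-\beta/2$$
is the Poincar\'e class in $H^1(J)\otimes H^1(C)$, and $\psi_3(1)|_J=0$.
\end{lem}

\begin{proof}
By Grothendieck--Riemann--Roch, $\nch|_{J\times S}$ is the pushforward of $e^\xi$. So $\psi_k(\gamma)|_J=\int_C\gamma\,\xi^k$. The two conditions in \eqref{eqn_normalization} say that the components of $\xi$ in $H^2(C)$ and $H^2(J)$ vanish. In particular $\xi^3=0$.
\end{proof}

\section{Sheaves with non-integral support}\label{sec_dimension}

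In this section we bound the fibres of $h$ and compare the bound with the codimension of the strata of $|L|$. For an effective divisor $D=\sum m_iC_i$ we put
$$p_a(D)=1+\tfrac12(D^2+K\cdot D),\qquad \ex(D)=\tfrac12\sum_i(m_i^2-m_i)(K\cdot C_i)^+ .$$

\subsection{Sheaves with fixed support}

Bounds of the following kind are due to Yuan \cite{Yuan}. We give a direct proof by a local isotropy argument, modelled on the fact that the global nilpotent cone is Lagrangian \cite{Lau}, \cite{Gin}.

\begin{prop}\label{prop_fibre}
The stack of pure one-dimensional sheaves with Fitting support $D$ has dimension at most $p_a(D)-1+\ex(D)$.
\end{prop}

\begin{proof}
Take an irreducible component with its reduced structure. A dense open substack of it is a gerbe over a smooth variety $T$. Let $k$ be an algebraic closure of $\cc(T)$, and let $F$ be the corresponding sheaf on $S_k$. The component has dimension $\dim T-\dim\End(F)$, and the Kodaira--Spencer map
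$$\kappa:\mathrm{Der}_\cc(k)\to\Ext^1(F,F)$$
is injective.

\emph{Step 1: reduction to a local statement.}
Put $\sE^i=\sExt^i(F,F)$. Since $F$ has projective dimension one, only $\sE^0$ and $\sE^1$ are nonzero, and $\sE^0$ is pure. There is an exact sequence
$$0\to H^1(\sE^0)\to\Ext^1(F,F)\to H^0(\sE^1)\to0 .$$
The complex $R\mathcal Hom(F,F)$ is self-dual. This gives an exact sequence
$$0\to\tau\to\sE^1\to\sExt^1(\sE^0,\sO)\to0,$$
where $\tau$ is the maximal subsheaf of finite length. By Serre duality the last term has Euler characteristic $-\chi(\sE^0\otimes K)$. Let $e_i$ be the length of $\sE^0$ at the generic point of $C_i$. It is the length of the endomorphism ring of a module of length $m_i$ over a discrete valuation ring, so $m_i\le e_i\le m_i^2$. Since $\chi(\sE^1)-\chi(\sE^0)=D^2$, we get
$$\len(\tau)=D^2+2\chi(\sE^0)+\sum e_i\,K\cdot C_i .$$

We claim that, for each closed point $p$ of $D_k$, the image of $\kappa$ in the stalk $\sE^1_p$ lies in $\tau_p$ and has dimension at most $\frac12\len(\tau_p)$. Granting this,
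$$\dim T-\dim\End(F)\le-\chi(\sE^0)+\tfrac12\len(\tau)=\tfrac12\Bigl(D^2+\sum e_i\,K\cdot C_i\Bigr)\le p_a(D)-1+\ex(D).$$

\emph{Step 2: a local model.}
Choose \'etale coordinates $x,y$ near $p$, defined over $\cc$, with $x$ nonconstant on the components of $D$. Put $a=x(p)$, $b=y(p)$ and $z=x-a$. The completed stalk of $F$ is a finite free $k[[z]]$-module. On it $y$ acts by a matrix $Y\in\fg[[z]]$, where $\fg$ is a matrix algebra over $k$. The only eigenvalue of $Y(0)$ is $b$. The matrix $y-Y$ presents the completed stalk. So the completion of $\sE^1_p$ is $\fg[[z]]/[\fg[[z]],Y]$.

Extend $\partial\in\mathrm{Der}_\cc(k)$ continuously to $k((z))$ by $\partial x=0$, that is, $\partial z=-\partial a$. Up to sign, the germ of $\kappa(\partial)$ is the class of $\partial Y$.

Since $D$ is defined over $\cc$, some nonzero polynomial in $\cc[x,y]$ annihilates $F$ near $p$. Hence $a$ and $b$ are algebraically dependent over $\cc$, and the eigenvalues of $Y$ are algebraic over $\cc(x)$. Let $Y_0$ be the rational canonical form of $Y$ over $k((z))$. Its entries lie in $k[[z]]$ and are algebraic over $\cc(x)$, so $\partial Y_0=0$ for every $\partial$. Write $Y=GY_0G^{-1}$ with $G$ invertible over $k((z))$. Then
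$$\partial Y=[\partial G\cdot G^{-1},Y].$$
So the class of $\partial Y$ is killed by a power of $z$, and it lies in $\tau_p$.

\emph{Step 3: a symplectic form.}
Elements of $\tau_p$ are represented by matrices $u=[X,Y]\in\fg[[z]]$ with $X\in\fg((z))$. The formula
$$\sigma(u_1,u_2)=\Res\tr(X_1u_2)\,dz=\Res\tr(Y[X_1,X_2])\,dz$$
gives a well defined alternating form on $\tau_p$. We check that it is nondegenerate. Suppose that $\sigma(u_1,\cdot)=0$. Then $\tr(X_1\,\cdot)$ takes values in $k[[z]]$ on $\fg[[z]]\cap[\fg((z)),Y]$, which is a direct summand of $\fg[[z]]$. So it agrees there with $\tr(X'\,\cdot)$ for some $X'\in\fg[[z]]$. Then $X_1-X'$ commutes with $Y$, and $u_1=[X',Y]$ is zero in $\tau_p$.

\emph{Step 4: isotropy.}
It remains to show that $\sigma(\partial_1Y,\partial_2Y)=0$ for any two derivations. By Smith normal form, $G=G_1z^\mu G_2$, where $G_1,G_2$ are invertible over $k[[z]]$ and $\mu$ is a diagonal integer matrix. After a change of basis we may assume that $G_1=1$. Put
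$$Y'=G_2Y_0G_2^{-1},\qquad \theta_i=\partial_iG_2\cdot G_2^{-1},\qquad a_i=\partial_ia .$$
The matrices $Y'$ and $\theta_i$ lie in $\fg[[z]]$, and $\partial_iY'=[\theta_i,Y']$. Write $f=\tr(\mu Y')=f_0+f_1z+\cdots$. The constant term of $\partial_if$ is $\partial_if_0-a_if_1$. Conjugating by $z^{-\mu}$, we find
\begin{align*}
\sigma(\partial_1Y,\partial_2Y)
&=\Res\tr\Bigl(Y'\Bigl[\theta_1-\frac{a_1\mu}{z},\ \theta_2-\frac{a_2\mu}{z}\Bigr]\Bigr)dz\\
&=(a_2\,\partial_1f-a_1\,\partial_2f)|_{z=0}
=a_2\,\partial_1f_0-a_1\,\partial_2f_0 .
\end{align*}
Both $Y'$ and $Y=z^\mu Y'z^{-\mu}$ are integral, so $Y'(0)$ is block triangular with respect to the eigenspaces of $\mu$. Its only eigenvalue is $b$. Therefore $f_0=b\tr(\mu)$. The last expression is then a multiple of $\partial_2a\,\partial_1b-\partial_1a\,\partial_2b$. This vanishes because $a$ and $b$ are algebraically dependent over $\cc$.
\end{proof}

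Suppose that $D=D_1+D_2\in|L|$ with $D_1,D_2$ effective and $0<H\cdot D_1\le H\cdot D_2$. The Hodge index theorem gives
\begin{equation}\label{eqn_connected}
D_1\cdot D_2\ \ge\ n\,H\cdot D_1-\frac{(H\cdot D_1)^2}{H^2}\ \ge\ \frac n2\,H\cdot D_1 .
\end{equation}

\begin{cor}\label{cor_fibre}
If $n\ge4$, then $\dim h^{-1}(D)\le g+\ex(D)$ for every $D\in|L|$.
\end{cor}

\begin{proof}
Consider the polystable sheaves whose stable summands have supports $D_1,\dots,D_s$. By Proposition \ref{prop_fibre} they form a set of dimension at most $\sum_j(p_a(D_j)+\ex(D_j))$. We have $\sum\ex(D_j)\le\ex(D)$. If $s\ge2$, then \eqref{eqn_connected} gives
$$\sum_j p_a(D_j)=g+s-1-\tfrac12\sum_jD_j\cdot(D-D_j)\le g .\qedhere$$
\end{proof}

\subsection{Strata of the linear system}

Partition the set of non-integral curves in $|L|$ into finitely many irreducible locally closed strata, along which the numerical classes and multiplicities of the components are constant.

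\begin{prop}\label{prop_strata}
For $n\gg0$, every stratum $\Sigma$ satisfies $\dim\Sigma\le N-n/2$. If $\lambda=\lambda(S,H)<1$, then moreover $\dim\Sigma+\ex(D)\le N-n/2$ for $D\in\Sigma$.
\end{prop}

\begin{proof}
Fix a very ample curve $A$ such that $A-K$ is ample. Let $R$ be a nef effective divisor such that $L-R$ is numerically equivalent to an effective divisor. By Kodaira vanishing,
$$h^0(\sO(R))\le\chi(\sO(R+A))=\chi(\sO(R))+O(n).$$
Since the Picard scheme has dimension $q$, the effective divisors in the numerical class of $R$ form a family of dimension at most $\chi(\sO(R))+O(n)$. Note also that $|K\cdot C|=O(H\cdot C)$ for all curves $C$.

For $D=\sum m_iC_i\in\Sigma$ we choose a decomposition $D=R+E$ with $E\ne0$, and we put $d=H\cdot E$.

\emph{Case 1: $D$ has a multiple component, or a component with negative square.}
Let $R$ be the sum of the components with $C_i^2\ge0$, each taken once. Then $R$ is nef, and
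$$L^2-R^2=L\cdot E+R\cdot E\ge nd .$$
An integral curve with negative square is determined by its numerical class. So $R$ determines $D\in\Sigma$ up to finitely many choices, and
$$\dim\Sigma\le\chi(\sO(R))+O(n)=N-\tfrac12(L^2-R^2)+O(n).$$
Write $E=\sum m_i'C_i$. Then $m_i^2-m_i\le m_i'^2+m_i'$. Applying Definition \ref{defn_lambda} to $\Delta=E/n$ gives
$$\ex(D)\le\tfrac12\lambda(L^2-R^2)+O(n).$$

\emph{Case 2: $D$ is reduced and all its components are nef.}
Write $D=R+E$ with $R,E$ effective and $0<d\le H\cdot R$. Then $\ex(D)=0$, and by \eqref{eqn_connected}
$$\dim\Sigma\le\chi(\sO(R))+\chi(\sO(E))+O(n)=N-R\cdot E+O(n)\le N-\tfrac12nd+O(n).$$

In both cases $\dim\Sigma\le N-\frac12nd+O(n)$. If $\lambda<1$, then also $\dim\Sigma+\ex(D)\le N-\frac12(1-\lambda)nd+O(n)$. This proves the proposition when $d\ge d_0$, for some $d_0$ depending only on $S$ and $H$.

The effective divisors $E$ with $d<d_0$ form a bounded family. For these we have $\ex(D)=O(1)$. For $n\gg0$, Kodaira vanishing gives $h^0(L(-E))=N-nd+O(1)$. Hence $\dim\Sigma+\ex(D)\le N-n+O(1)$.
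\end{proof}

\begin{cor}\label{cor_codim}
Let $n\gg0$. The complement of $U$ in $|L|$ and the complement of $J_\chi$ in $\Mint$ have codimension at least $r$. If $\lambda(S,H)<1$, then $M_{L,\chi}$ is irreducible, and the complement of $J_\chi$ in it has codimension at least $r$.
\end{cor}

\begin{proof}
The first statement follows from Propositions \ref{prop_U} and \ref{prop_strata}, since $r\le n/2$.

Suppose that $\lambda<1$. Let $\MM$ be the stack of semistable sheaves with coarse space $M_{L,\chi}$. By deformation theory, the stack of all coherent sheaves has dimension at least $-\chi(F,F)=L^2$ along each component through $F\in\MM$. Fixing the class of the determinant imposes at most $q$ conditions. So each component of $\MM$ has dimension at least $L^2-q$. By Propositions \ref{prop_fibre} and \ref{prop_strata}, the sheaves with non-integral support form a substack of dimension at most $N+g-1-n/2$. This is less than $L^2-q$ for $n\gg0$. Therefore $\Mint$ is dense in $M_{L,\chi}$. The codimension bound follows from Corollary \ref{cor_fibre} and Proposition \ref{prop_strata}.
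\end{proof}

\section{Hecke operators and the perverse filtration}\label{sec_hecke}

In this section we prove that multiplication by $\psi_k(\gamma)$ raises the perverse filtration of $H^*(J_\chi)$ by at most $k$. There is no restriction on the cohomological degree. All operators act on $\bigoplus_\chi H^*(J_\chi)$.

\subsection{The Hecke correspondence}

Let $Z=\pp(\FF)$ be the space of length one quotients $F\to\cc_x$ with $F\in J_\chi$. It comes with proper maps
$$p:Z\to J_\chi,\qquad p':Z\to J_{\chi-1},\qquad \zeta:Z\to\sC .$$
They record $F$, the kernel of the quotient, and the pair consisting of the support of $F$ and the point $x$. Let $s:Z\to S$ record $x$. As in \S\ref{subsec_taut}, we pass to a $\mu_\nu$-gerbe whenever the universal sheaf is needed.

Choose a resolution $0\to V_1\to V_0\to\FF\to0$ by vector bundles; they have equal rank. Then $Z\subset\pp(V_0)$ is the zero locus of the map from $V_1$ to the universal quotient line bundle $\sL$. The localized Euler class defines a class $[Z]^{\mathrm{vir}}$ of dimension $N+g+1$. Over a smooth curve $C$ we have $Z=J\times C$, and over the locus of smooth curves $[Z]^{\mathrm{vir}}$ is the fundamental class. With the notation of \eqref{eqn_normalization}, put
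$$\ell=c_1(\sL)+p^*\epsilon+a\,s^*\omega\in H^2(Z).$$

\begin{defn}
For $u\in H^e(Z)$ we define
$$T[u]:H^*(J_{\chi-1})\to H^{*+e-2}(J_\chi),\qquad T[u](\alpha)=p_*\bigl(u\cdot p'^*\alpha\cap[Z]^{\mathrm{vir}}\bigr).$$
For $\gamma\in H^*(S)$ we abbreviate $s^*\gamma$ to $\gamma$ inside $T[\,\cdot\,]$.
\end{defn}

The correspondence $Z$ lies over $U$. So $T[u]$ is induced by a morphism $\sK_{\chi-1}\to\sK_\chi[e-2]$. For a class $\psi=\psi_k(\gamma)$, put $w(\psi)=p'^*\psi-p^*\psi$. By the projection formula, the graded commutator with multiplication by $\psi$ is
\begin{equation}\label{eqn_commutator}
\bigl[T[u],\psi\bigr]=T[u\cdot w(\psi)].
\end{equation}

\begin{lem}\label{lem_hecke}
Let $R\subset H^*(Z)$ be the subring generated by $\eta$ and $s^*H^*(S)$.
\begin{enumerate}
\item For $k\ge1$, the class $w(\psi_k(\gamma))+k\,s^*\gamma\,\ell^{k-1}$ is an $R$-linear combination of classes $\ell^i$ with $i\le k-2$ and classes $p^*\psi_i(\gamma')$ with $i\le k-1$.
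\item The operator $T[\omega]$ sends tautological classes to tautological classes.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma\subset Z\times S$ be the graph of $s$. The map $p'$ is given by the kernel of $p^*\FF\to\sL\otimes\sO_\Gamma$. Therefore
$$p'^*\nch=\bigl(p^*\nch-[\Gamma]\,e^{\ell}\td(S)^{-1}\bigr)\cdot\exp\bigl(\omega+s^*\omega-\eta/L^2\bigr).$$
Here $\omega$ is pulled back from the factor $S$, and the exponential is the one that restores the conditions \eqref{eqn_normalization}. Taking K\"unneth components gives (1).

By (1), statement (2) reduces to showing that $p_*(s^*\gamma\,\ell^i\cap[Z]^{\mathrm{vir}})$ is tautological. The projective bundle formula gives
$$(p,s)_*\bigl(c_1(\sL)^i\cap[Z]^{\mathrm{vir}}\bigr)=c_{i+1}(V_1^\vee-V_0^\vee).$$
This identity is compatible with a formal twist of $V_0$, $V_1$ and $\sL$ by a class of degree two. Twisting by $\epsilon+a\omega$ shows that the pushforward of $\ell^i$ is a polynomial in the classes $\nch_j$.
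\end{proof}

\subsection{Operators of low order}

We say that an operator has \emph{order} at most $k$ if it sends $P_i$ into $P_{i+k}$ for all $i$. An operator induced by a morphism $\sK_{\chi'}\to\sK_\chi[e]$ has order at most $e$. On graded pieces it is induced by morphisms $\sP_i\to\sP_{i+e}$. These are morphisms between intersection complexes with full support, so they are determined by the action on the cohomology of the smooth fibres.

\begin{lem}\label{lem_low}
\begin{enumerate}
\item $T[1]$ has order at most $-2$. Multiplication by $\eta$ has order at most $0$, and multiplication by $\psi_3(1)$ has order at most $3$.
\item $T[\omega]$ and $T[\ell]$ have order at most $0$. On $\gr^P_i$, the operator $T[\omega]$ is bijective and
$$T[\ell]=(\pm i+L^2/2)\,T[\omega],$$
with a sign independent of $i$ and $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $T[1]$ has degree $-2$. The class $\eta$ comes from $U$, so it acts on each summand of \eqref{eqn_decomposition}. The class $\psi_3(1)$ has degree four and vanishes on smooth fibres by Lemma \ref{lem_fibre}. This proves (1).

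The operators in (2) have degree zero, so it is enough to compute over a smooth curve $C$. There $p'(F,x)=F(-x)$. Since $\int_C\omega=1$, the operator $T[\omega]$ is pullback by a translation. We use it to identify the cohomology rings of the two Jacobians.

We have $\ell=\xi+\beta/2$ on $J\times C$, and the term $\beta/2$ contributes the scalar $L^2/2$. The operator $\alpha\mapsto\int_C\xi\cdot p'^*\alpha$ depends only on the component of $p'^*\alpha$ in $H^*(J)\otimes H^1(C)$. So it is a derivation of $H^*(J)=\bigwedge^*H^1(J)$. The class $\xi$ identifies $H_1(J)$ with $H^1(C)$, and under this identification the Abel--Jacobi map induces Poincar\'e duality $H_1(C)\to H^1(C)$ up to sign. Hence the derivation is $\pm1$ on $H^1(J)$, and $\pm i$ on $H^i(J)$.
\end{proof}

The next lemma is proved over $\sC$ rather than over $U$. This makes the estimate independent of the degree of $\gamma$.

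\begin{lem}\label{lem_start}
For $k=0,1,2$ and all $\gamma\in H^*(S)$, the operator $T[\gamma\ell^k]$ has order at most $k$.
\end{lem}

\begin{proof}
By adjunction, pullback by $p'$ and virtual pushforward by $p$ give the outer arrows of a morphism on $\sC$,
$$\phi_k:\ \pi^*\sK_{\chi-1}\longrightarrow R\zeta_*\qq\xrightarrow{\ \ell^k\ }R\zeta_*\qq[2k]\longrightarrow\pi^!\sK_\chi[2k-2].$$
The operator $T[\gamma\ell^k]$ is obtained by pulling back to $\sC$, multiplying by $\gamma$, applying $\phi_k$ and pushing forward to $U$. All steps other than $\phi_k$ respect the decompositions \eqref{eqn_decomposition}.

Put $\sQ_i=\pi^*\sP_i[1]$ and $\sQ'_j=\pi^!\sP_j[-1]$. The components of $\phi_k$ are morphisms
\begin{equation}\label{eqn_component}
\sQ_i\to\sQ'_j[e],\qquad e=i-j+2k .
\end{equation}
We must show that they vanish when $j>i+k$, that is, when $e\le k-1$.

Let $\sC^\circ\subset\sC$ be the union of the smooth curves. The fibres of $\pi$ have dimension one, and $\sP_i$ is an intermediate extension. So $\sQ_i\in\pD^{\le0}$, and its restriction to $\sC\setminus\sC^\circ$ lies in $\pD^{\le-1}$. It follows that a morphism from $\sQ_i$ to an object of $\pD^{\ge0}$ vanishes if it vanishes on $\sC^\circ$. Dually, $\sQ'_j\in\pD^{\ge0}$, and a morphism from an object of $\pD^{\le0}$ to $\sQ_j'$ vanishes if it vanishes on $\sC^\circ$.

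On $\sC^\circ$ all our complexes have locally constant cohomology sheaves. Multiplication by $\ell$ is zero on those of $R\zeta_*\qq$, because $\ell|_{J\times\{x\}}=0$ by Lemma \ref{lem_fibre}.

Now \eqref{eqn_component} vanishes for $e<0$, which settles $k=0$. For $k=1$ and $e=0$ it vanishes on $\sC^\circ$, hence everywhere. For $k=2$, factor it as
$$\sQ_i\xrightarrow{\ f_1\ }\mathcal Y\xrightarrow{\ f_2\ }\sQ'_j[e],$$
where $\mathcal Y$ is a shift of $R\zeta_*\qq$ and each arrow contains one factor $\ell$. The composite of $f_1$ with $\mathcal Y\to\ptau_{\ge0}\mathcal Y$ vanishes on $\sC^\circ$, hence everywhere. So $f_1$ factors through $\ptau_{\le-1}\mathcal Y$. The restriction of $f_2$ to $\ptau_{\le-1}\mathcal Y$ vanishes for degree reasons if $e\le0$. If $e=1$, it vanishes on $\sC^\circ$, hence everywhere.
\end{proof}

\subsection{The Chern filtration}

\begin{thm}\label{thm_CP}
For all $k\ge0$ and $\gamma\in H^*(S)$, multiplication by $\psi_k(\gamma)$ has order at most $k$. In particular $C_iH^*(J_\chi)\subset P_iH^*(J_\chi)$.
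\end{thm}

\begin{proof}
Consider the statements
\begin{itemize}
\item[$(A_k)$] $\psi_k(\gamma)$ has order at most $k$ for all $\gamma$;
\item[$(B_k)$] $T[\gamma\ell^k]$ has order at most $k$ for all $\gamma$.
\end{itemize}
We know $(A_0)$ from Lemma \ref{lem_low}, and $(B_0),(B_1),(B_2)$ from Lemma \ref{lem_start}. The two implications below complete an induction. In both we use that $T[p^*\alpha\cdot u]=\alpha\cdot T[u]$.

\emph{If $k\ge1$, then $(A_i)$ for $i<k$ and $(B_i)$ for $i\le k$ imply $(A_k)$.}
The operator $\psi=\psi_k(\gamma)$ has order at most its cohomological degree. Suppose that it has order at most $m$, with $m>k$, and let $\bar\psi:\gr_i^P\to\gr^P_{i+m}$ be the induced map. By \eqref{eqn_commutator}, its commutators with $T[\omega]$ and $T[\ell]$ are $T[\omega\,w(\psi)]$ and $T[\ell\,w(\psi)]$. These have order at most $k$, by Lemma \ref{lem_hecke}(1) and the hypotheses. So $\bar\psi$ commutes with both $T[\omega]$ and $T[\ell]$ on $\gr^P$. Lemma \ref{lem_low}(2) then gives
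$$0=T[\ell]\,\bar\psi-\bar\psi\,T[\ell]=\pm m\,T[\omega]\,\bar\psi .$$
Hence $\bar\psi=0$, and $\psi$ has order at most $m-1$. Repeating this gives $(A_k)$.

\emph{If $k\ge3$, then $(A_i)$ and $(B_i)$ for $i<k$ imply $(B_k)$.}
By Lemma \ref{lem_low}(1), the operator
$$\bigl[[T[1],\psi_3(1)],\psi_{k-1}(\gamma)\bigr]=T\bigl[w(\psi_3(1))\,w(\psi_{k-1}(\gamma))\bigr]$$
has order at most $-2+3+(k-1)=k$. Give $\ell$ weight one and the ring $R$ weight zero. By Lemma \ref{lem_hecke}(1), the inserted class is $3(k-1)\gamma\ell^k$ plus monomials of weight at most $k$. These monomials involve only classes $\psi_i$ with $i<k$, and they have degree less than $k$ in $\ell$. So they contribute operators of order at most $k$, and $(B_k)$ follows.

The last assertion follows by applying products of the $\psi_k(\gamma)$ to $1\in P_0$.
\end{proof}

\section{The stable cohomology}\label{sec_stable}

In this section we compute $H^*(J_\chi)$ in low degrees and prove the positive results. We assume $n\gg0$, and we let $m_0$ be the largest integer smaller than $r/2$.

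\subsection{The product formula}

\begin{prop}\label{prop_product}
For $i+j\le m_0$, the number $n_{i,j}=\dim\gr_i^PH^{i+j}(J_\chi)$ is the coefficient of $x^it^j$ in $\Phi_S$.
\end{prop}

\begin{proof}
By \eqref{eqn_decomposition}, $n_{i,j}=\dim H^j(U,\sP_i[-N])$. This is independent of $\chi$, and it vanishes unless $i,j\ge0$.

Let $m\le m_0$. Since $L$ is $r$-very ample, the relative Hilbert scheme of $m$ points over all of $|L|$ is a $\pp^{N-m}$-bundle over $S^{[m]}$. Its fibres over $|L|$ have dimension at most $2m$. By Corollary \ref{cor_codim}, the complement of $\sC^{[m]}$ in it has codimension at least $r-m>m_0$. So $\sC^{[m]}$ is smooth, and
\begin{equation}\label{eqn_hilb}
H^*(\sC^{[m]})\cong H^*(S^{[m]})[\eta]\qquad\text{in degrees at most }m_0 .
\end{equation}
Write $p_t$ for the Poincar\'e series. Result (c) of \S\ref{subsec_U} and Macdonald's formula for the symmetric powers of a smooth curve give
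\begin{equation}\label{eqn_macdonald}
p_t(\sC^{[m]})=\sum_{i+l\le m}\ \sum_j n_{i,j}\,t^{i+j+2l},
\end{equation}
where $i,l\ge0$. Combine \eqref{eqn_hilb} and \eqref{eqn_macdonald} with G\"ottsche's formula \cite{Got}. Modulo $(y^{m_0+1},t^{m_0+1})$ we obtain
$$\frac{\sum n_{i,j}\,y^it^{i+j}}{(1-y)(1-yt^2)}\equiv\frac1{1-t^2}\prod_{m\ge1}\frac{(1+y^mt^{2m-1})^{b_1}(1+y^mt^{2m+1})^{b_1}}{(1-y^mt^{2m-2})(1-y^mt^{2m})^{b_2}(1-y^mt^{2m+2})}.$$
The right hand side multiplied by $(1-y)(1-yt^2)$ is $\Phi_S(yt,t)$.
\end{proof}

\subsection{Free generation}

\begin{prop}\label{prop_free}
For every $\chi$, the map $\sA\to H^*(J_\chi)$ is bijective in degrees at most $m_0$. In these degrees $C_\bullet=P_\bullet$.
\end{prop}

\begin{proof}
We work in degrees at most $m_0$ throughout. By Proposition \ref{prop_product}, the source and the target have the same dimension in each degree.

First take $m=m_0$ and $\chi=1-g-m$, and consider the Abel map \eqref{eqn_abel}. Let $\mathcal W\subset\sC^{[m]}\times S$ be the universal subscheme. The ideal of $\mathcal W$ in the universal curve has Chern character $1-e^{-\beta-\eta}-\ch(\sO_{\mathcal W})$. Hence
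$$\ch(\sO_{\mathcal W})=1-e^{-\beta-\eta}-\nch\cdot e^{-\epsilon-a\omega}$$
for some $a\in\qq$ and $\epsilon\in H^2(\sC^{[m]})$, where $\nch$ is pulled back from $J_\chi\times S$. By Li, Qin and Wang \cite{LQW}, the ring $H^*(S^{[m]})$ is generated by the K\"unneth components of the Chern character of the universal subscheme. With \eqref{eqn_hilb}, this shows that the composite
$$\sA[\epsilon]\to H^*(J_\chi)[\epsilon]\to H^*(\sC^{[m]})$$
is onto. By \eqref{eqn_macdonald}, its source and target both have Poincar\'e series $\Phi_S(t,t)/(1-t^2)$ modulo $t^{m_0+1}$. So the composite is bijective. Therefore $\sA\to H^*(J_\chi)$ is injective, and hence bijective.

By Lemmas \ref{lem_hecke}(2) and \ref{lem_low}(2), $T[\omega]$ is a bijection of degree zero that sends tautological classes to tautological classes. So surjectivity for $\chi$ implies surjectivity for $\chi+1$. The isomorphism $J_\chi\cong J_{\chi+L^2}$ preserves $\nch$. Thus the map is surjective, and hence bijective, for every $\chi$.

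Finally $C_i\subset P_i$ by Theorem \ref{thm_CP}. The two spaces have the same dimension in each degree, by the first statement and Proposition \ref{prop_product}.
\end{proof}

\subsection{Proof of Theorems \ref{thm_integral} and \ref{thm_whole}}\label{subsec_proofs}

Take $c=1/(3n_0)$, so that $cn\le m_0<r$ for $n\gg0$. By Corollary \ref{cor_codim} and Lemma \ref{lem_restriction}, the restriction $\IH^j(\Mint)\to H^j(J_\chi)$ is a filtered isomorphism for $j<r$. So Theorem \ref{thm_integral} follows from Propositions \ref{prop_product} and \ref{prop_free}.

If $\lambda(S,H)<1$, then $M_{L,\chi}$ is irreducible of dimension $N+g$ by Corollary \ref{cor_codim}. The same corollary and Lemma \ref{lem_restriction} show that $\IH^j(M_{L,\chi})\to H^j(J_\chi)$ is a filtered isomorphism for $j<r$. This proves Theorem \ref{thm_whole}. \qed

\begin{example}\label{example_lambda}
We give two classes of examples with $\lambda<1$ in which $-K$ need not be nef.

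(1) Let $S$ be fibred over a curve with fibre class $f$, and suppose that $af-K$ is nef for some $a\ge0$. This holds for relatively minimal ruled and elliptic surfaces. Let $H=H_0+mf$ with $H_0$ ample and $m>0$. Take $\Delta$ as in Definition \ref{defn_lambda}. If $K\cdot C_i>0$, then $f\cdot C_i\ge1$, so $H\cdot C_i\ge m$. Moreover $x_i\,K\cdot C_i\le af\cdot\Delta\le af\cdot H_0$. The denominator in Definition \ref{defn_lambda} is at least $H\cdot\Delta$. Hence $\lambda(S,H)\le af\cdot H_0/m$, and Theorem \ref{thm_whole} applies once $m>af\cdot H_0$.

(2) Let $S$ be the Hirzebruch surface with a section $C$ of square $-e\le-3$, and let $H$ be any ample class. Every other integral curve is nef and has negative canonical degree. If $C$ has coefficient $x$ in $\Delta$, then $(H-\Delta)^2\le(H-xC)^2\le H^2-ex^2$. Hence $\lambda(S,H)\le(e-2)/e$.
\end{example}

\section{Failure of stabilization}\label{sec_counter}

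In this section we show that a large family of sheaves with non-integral support forces extra intersection cohomology in low degree.

\subsection{An obstruction}

\begin{prop}\label{prop_obstruction}
Let $S$ and $H$ be arbitrary, and let $n\gg0$. If $M=M_{L,\chi}$ is reducible, then $\dim\IH^0(M)>b_0^\infty(S)$. If $M$ is irreducible and $M\setminus J_\chi$ contains a closed subvariety $Y$ of codimension $e$ with $2e\le m_0$, then $\dim\IH^{2e}(M)>b_{2e}^\infty(S)$.
\end{prop}

\begin{proof}
The first statement holds because $b_0^\infty(S)=1$. For the second, Proposition \ref{prop_free} shows that $H^{2e}(J_\chi)$ has dimension $b_{2e}^\infty(S)$ and is tautological. In particular it is pure of weight $2e$. Let $\widetilde M\to M$ be a resolution which is an isomorphism over $J_\chi$. By purity, $H^{2e}(\widetilde M)\to H^{2e}(J_\chi)$ is onto. In the decomposition theorem for $\widetilde M\to M$, all summands other than $\IC_M$ are supported outside $J_\chi$. Therefore
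\begin{equation}\label{eqn_onto}
\IH^{2e}(M)\to H^{2e}(J_\chi)
\end{equation}
is onto.

By \cite{BBFGK}, the inclusion $i:Y\to M$ admits a morphism $i^*\IC_M[-\dim M]\to\IC_Y[-\dim Y]$ compatible with the maps from the constant sheaves. Its dual lifts the homology class $[Y]$ to an element of $\IH^{2e}(M)$ supported on $Y$. This element is nonzero, since $[Y]\ne0$ in the homology of the projective variety $M$. It lies in the kernel of \eqref{eqn_onto}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_counter}}\label{subsec_counter}

Take $H=C$ and $L=\sO(mC)$. Since $K\cdot C\ge C^2>0$, we have $p_a(C)\ge2$. We first note that $C$ carries a stable vector bundle of rank $m$ and Euler characteristic $\chi$. This is classical if $C$ is smooth.

For $\chi=-1$ we argue by induction on $m$. A pure sheaf with $\chi=-1$ is stable exactly when all its nonzero subsheaves have negative Euler characteristic. Let $F_1$ and $G$ be line bundles on $C$ with $\chi(F_1)=-1$ and $\chi(G)=0$. Suppose that $F_{m-1}$ is a stable bundle of rank $m-1$ with $\chi=-1$. Then $\chi(G^{-1}\otimes F_{m-1})<0$, so there is a nonsplit extension
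$$0\to F_{m-1}\to F_m\to G\to0$$
on $C$. A nonzero subsheaf of $F_m$ with $\chi\ge0$ would meet $F_{m-1}$ trivially and map isomorphically onto $G$. This would split the extension, so $F_m$ is stable.

At a stable vector bundle $F$ of rank $m$, the moduli space of sheaves on $C$ is smooth of dimension
$$h^1(C,\mathcal End\,F)=m^2(p_a(C)-1)+1=L^2+1+\tfrac12m^2(K\cdot C-C^2).$$
Such bundles are stable on $S$ for every polarization, and their Fitting support is $mC$. So $M\setminus J_\chi$ contains a closed subvariety $Y$ of dimension $L^2+1$. If $M$ is irreducible, then it has dimension $L^2+\chi(\sO_S)$, and $Y$ has codimension $\chi(\sO_S)-1$, which is independent of $m$. Proposition \ref{prop_obstruction} gives the required inequality in both the reducible and the irreducible case.

A smooth hyperplane section $C$ of a smooth surface of degree $d$ in $\pp^3$ satisfies $K\cdot C=(d-4)C^2$. This gives the last assertion. \qed

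\begin{example}
For $d\ge6$ and $m\gg0$ the family above has dimension greater than $\dim\Mint$, so $M$ is reducible. For a quintic we have $\dim\Mint=L^2+5$. Letting the plane vary gives a family of dimension $L^2+4$. So either $\IH^0(M)$ or $\IH^2(M)$ is already too large.
\end{example}

\subsection{Proof of Corollary \ref{cor_picard}}\label{subsec_picard}

Theorem \ref{thm_whole} shows that (3) implies (1). Every curve on $S$ is ample and numerically proportional to $H$. So Theorem \ref{thm_counter} shows that (1) implies (2).

Assume (2), and write $K\equiv\kappa H$. If $\kappa\le0$, then $\lambda=0$. Otherwise let $t_0H$ be the numerical class of an integral curve of least degree. By (2) we have $\kappa<t_0$. Take $\Delta=\sum x_iC_i$ as in Definition \ref{defn_lambda}, with $C_i\equiv t_iH$, and put $u=\sum x_it_i\in(0,1]$. Then
$$\sum_ix_i^2\,K\cdot C_i\le\frac{\kappa}{t_0}\,u^2H^2,\qquad H^2-(H-\Delta)^2=(2u-u^2)H^2\ge u^2H^2 .$$
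Hence $\lambda(S,H)\le\kappa/t_0<1$, which is (3). \qed

\end{document}
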